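\documentclass[12pt]{article}
\usepackage[margin=1.0in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{openquestion}[theorem]{Open question}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Pf}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\ex}{\mathbf{e}}
\newcommand{\br}{\mathbf{b}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{\textbf{Optimal transport on random hyperbolic surfaces with cusps and the assignment problem on the Brownian sphere}}
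\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Budd \& Lions \cite{BL25} extended Mirzakhani's integration formula to closed geodesics that are globally shortest, or \emph{tight}. We extend it to families of geodesics that are jointly shortest, namely those that solve an optimal transport problem between cusps. On a Weil--Petersson random surface of any genus, such a family is a uniform plane tree, independent of its complement. With the scaling limit of Budd \& Curien \cite{BC25}, this solves the random assignment problem on the Brownian sphere. For every $k$ we obtain the law and the mean of the optimal cost of matching $k$ red to $k$ blue uniform points. The cost is almost surely equivalent to $2^{1/4}\pi^{-3/2}\Gamma(1/4)^2\,k^{3/4}$, and its fluctuations are of order $\sqrt k$ and are not Gaussian. We also give the law and the mean of the Wasserstein distance for arbitrary masses.
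\end{abstract}

\section{Introduction}

\paragraph{Random hyperbolic surfaces with many cusps.}
Let $\Pf^{\WP}_{g,n}$ be the Weil--Petersson probability measure on hyperbolic surfaces of genus $g$ with $n$ labelled cusps. Mirzakhani's integration formula \cite{Mir07} computes sums over all simple geodesics of a given topological type. When $n$ is large, however, the metric is governed by the few geodesics that are globally shortest. In genus $0$ this metric, divided by $n^{1/4}$, converges to a multiple of the Brownian sphere \cite{BC25}, the universal scaling limit of random planar maps \cite{LG13,Mie13}.

Building on \cite{BZ24,BGM22}, Budd and Lions \cite{BL25} showed that global minimality of disjoint closed geodesics can be tested after cutting along them. It is therefore compatible with the integration formula. This raises the question of how much of the metric can be computed exactly. The known formulas for mutual distances mostly involve two or three points \cite{BG08,BMZ25,Mou25}. We show that the same principle solves an optimization problem that couples any number of points.

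\paragraph{The random assignment problem.}
Given independent uniform points $x_1,y_1,x_2,y_2,\ldots$ of a metric probability space with distance $D$, set
\[
C_k=\min_{\sigma\in\mathfrak S_k}\sum_{i=1}^k D(x_i,y_{\sigma(i)}).
\]
If the distances are replaced by independent exponential variables, the mean is $\sum_{i\le k}i^{-2}$. This is Parisi's formula, proved in \cite{LW04,NPS05} after Aldous \cite{Ald01} had established the limit $\zeta(2)$. See \cite{Was26,Mor26} for the law and the fluctuations in this mean-field model.

With true distances, exact formulas are available on the line and on trees. In the unit square $C_k$ has order $\sqrt{k\log k}$ \cite{AKT84}. The leading constant in dimension two was found for the quadratic cost in \cite{AST19}, and very recently for all powers on the flat torus in \cite{AGGT26}. In dimension $d\ge3$ one knows that $C_k/k^{1-1/d}$ converges \cite{DY95}, but the limit is unknown. Fluctuations of the quadratic cost on tori are studied in \cite{FM26,Fen26}. We know of no space of dimension larger than one for which the law or the mean of $C_k$ has been computed for all $k$.

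\paragraph{Main results.}
From now on the points are sampled in the unit-area Brownian sphere $(\mathbf S,D,\mu)$, which has Hausdorff dimension $4$. Expectations are taken over both the space and the points.

\begin{theorem}\label{thm:assignment}
Let $\beta=2^{1/4}\pi^{-3/2}\Gamma(\tfrac14)^2=2.8073\ldots$
\begin{enumerate}
\item[(i)] For every $k\ge1$,
\[
\E[C_k]=\frac{3\cdot2^{1/4}\,\Gamma(\frac54)}{\sqrt\pi}\;k\;{}_3F_2\big(1-k,\tfrac14,\tfrac12;\tfrac34,2;1\big)=\beta k^{3/4}+O(\sqrt k).
\]
\item[(ii)] Almost surely, $C_k/k^{3/4}\to\beta$.
\item[(iii)] The variables $(C_k-\E[C_k])/\sqrt k$ converge in distribution to the variable $\Xi$ defined in \eqref{eq:Xi}, which is neither constant nor Gaussian.
\end{enumerate}
\end{theorem}

For instance $\E[C_2]=\frac{11}{6}\E[C_1]$ and $\E[C_3]=\frac{145}{56}\E[C_1]$. The exact law of $C_k$ is given in Proposition~\ref{prop:chords}.

Both the mean and the law are special cases of results for arbitrary masses. Let $a\in\R^N$ with $\sum_i a_i=0$, and write $a_A=\sum_{i\in A}a_i$ for $A\subset[N]=\{1,\ldots,N\}$. We call $i$ a \emph{source} if $a_i<0$ and a \emph{sink} if $a_i>0$. Given costs $(d_{ij})$, let $W(a)$ be the least cost of transporting the mass from the sources to the sinks. By duality,
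\begin{equation}\label{eq:dual}
W(a)=\max\Big\{\sum_i a_if_i\;:\;f_j-f_i\le d_{ij}\text{ for all sources $i$ and sinks $j$}\Big\}.
\end{equation}
On the Brownian sphere we take $d_{ij}=D(x_i,x_j)$. Then $W(a)$ is the Wasserstein distance $\mathcal W_1$ between the negative and positive parts of $\sum_i a_i\delta_{x_i}$.

\begin{theorem}\label{thm:mean}
Let $\kappa=2^{-5/4}\Gamma(\frac74)/\pi$, and let $U_1,\ldots,U_N$ be independent and uniform in $[0,1]$. On the Brownian sphere, for every $a$ of sum zero,
\[
\E[W(a)]=\kappa\sum_{\emptyset\ne A\subsetneq[N]}\mathrm B\big(|A|-\tfrac34,\,N-|A|-\tfrac34\big)\,|a_A|
=\kappa\int_0^1\E\Big|\sum_i a_i\one_{U_i\le u}\Big|\,\frac{\mathrm du}{(u(1-u))^{7/4}},
\]
where $\mathrm B$ is the Beta function.
\end{theorem}

The last expression is the mean cost of the same problem on the real line, for points whose quantile function has derivative $\kappa(u(1-u))^{-7/4}$. On average, transport on the Brownian sphere is thus exactly one-dimensional.

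We say that $a$ is \emph{generic} if $a_A\neq0$ whenever $\emptyset\ne A\subsetneq[N]$. The optimal \emph{potential} $f$ in \eqref{eq:dual} is then unique up to an additive constant. A tree on $[N]$ is \emph{compatible} with $a$ if every edge joins a source to a sink, and if removing any edge leaves positive total mass on the side of its sink. A \emph{plane} tree carries a cyclic order of the edges at each vertex. Let $Z$ be the head of the Brownian snake, extended with period $1$.

\begin{theorem}\label{thm:law}
Let $a$ be generic. Let $T$ be a uniform plane tree compatible with $a$, and let $u_1<\cdots<u_{N-1}$ be ordered uniform points of $[0,1]$, with $T$, $(u_r)$ and $Z$ independent. List the $2N-2$ corners of $T$ in contour order, starting from a uniform sink corner, and give them the values
\begin{equation}\label{eq:values}
Z_{u_1},\quad\min_{[u_1,u_2]}Z,\quad Z_{u_2},\quad\ldots,\quad Z_{u_{N-1}},\quad\min_{[u_{N-1},u_1+1]}Z .
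\end{equation}
Let $f_i$ be the largest value around $i$ if $i$ is a sink, and the smallest if $i$ is a source. Up to an additive constant, $f$ has the law of the optimal potential on the Brownian sphere. In particular $W(a)$ has the law of $\sum_ia_if_i$.
\end{theorem}

Since $W$ is continuous in $a$, this determines its law for non-generic masses too. All of the above comes from an exact statement that holds in every genus. On a hyperbolic surface, let $d_{ij}$ be the distance between the horocycles of length $1$ around the cusps $i$ and $j$.

\begin{theorem}\label{thm:tree}
Let $2\le N\le n$ and $2g+n\ge3$, let $a\in\R^N$ be generic, and let $X$ have law $\Pf^{\WP}_{g,n}$. Almost surely the optimal transport plan between the first $N$ cusps is unique, and its geodesics form an embedded plane tree $T$. This tree is uniform among the $(N-2)!$ plane trees compatible with $a$. It is independent of the surface obtained by cutting $X$ along $T$, and the law of the cut surface does not depend on $a$.
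\end{theorem}

The count $(N-2)!$ is due to Kochetkov \cite{Koc13}, and our proof recovers it. We give two further consequences. The first describes how sensitive the optimal matching is to a single point. The answer depends on neither $g$ nor $n$.

\begin{corollary}\label{cor:rematch}
Under $\Pf^{\WP}_{g,n}$ with $n\ge2k+1$, match $k$ given red cusps optimally to $k$ given blue cusps. Replace a given red cusp by a given unused cusp, and let $\mathcal R_k$ be the number of blue cusps whose partner changes. Then
\[
\Pf(\mathcal R_k=l)=\frac{2l}{k}\binom{2k}{k-l}\Big/\binom{2k}{k},\qquad 1\le l\le k .
\]
In particular $\mathcal R_k/\sqrt k$ converges to the law with density $2xe^{-x^2}$ on $\R_+$.
\end{corollary}

\begin{corollary}\label{cor:empirical}
Let $\mu_k$ be the empirical measure of $k$ uniform points of the Brownian sphere. Then
\[
\E[\mathcal W_1(\mu_k,\mu)]=\frac{\kappa}{k}\int_0^1\frac{\E|\mathrm{Bin}(k,u)-ku|}{(u(1-u))^{7/4}}\dd u
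\underset{k\to\infty}{\sim}\frac{2\kappa}{k^{1/4}}\int_0^\infty\frac{\E|\mathrm{Poisson}(x)-x|}{x^{7/4}}\dd x .
\]
\end{corollary}

The idea of the proof is that a transport plan is optimal when it is certified by a $1$-Lipschitz function, and that this can be tested on the cut surface. Lemma~\ref{lem:tight}, which makes this precise, is modelled on the cutting lemma of \cite[Section~3]{BL25}. We may then reglue the cut surface along any other tree. In particular we may use a star, for which the problem reduces to distances from one point. Cutting and regluing along geodesics is a familiar operation on planar maps \cite{Bet14,BGM22}, and the potentials play the role of the delays in Miermont's bijection \cite{Mie09}.

\paragraph{Open questions and conjecture.}
Theorem~\ref{thm:tree} holds in every genus, but our scaling limits rest on \cite{BC25} and are limited to genus $0$.

\begin{conjecture}
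On the unit-area Brownian surface of any genus, $C_k/k^{3/4}\to\beta$ almost surely.
\end{conjecture}

\begin{openquestion}
Can $\E[C_k]$ be computed under $\Pf^{\WP}_{g,n}$ when $g$, $n$ and $k$ all grow, for instance in the regime $n\gg g^3$ of \cite{BL25}, or when all the cusps are matched?
\end{openquestion}

\paragraph{Structure of the paper.}
Section~\ref{sec:prelim} collects the results we use. Section~\ref{sec:integration} contains the integration formula and the proof of Theorem~\ref{thm:tree}. In Section~\ref{sec:brownian} we pass to the Brownian sphere and prove Theorems~\ref{thm:law} and~\ref{thm:mean}. Theorem~\ref{thm:assignment} and the two corollaries are proved in Section~\ref{sec:assignment}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Hyperbolic surfaces with cusps}

\paragraph{Arcs.}
Let $\mathcal M_{g,n}$ be the moduli space of oriented hyperbolic surfaces of genus $g$ with $n\ge2$ labelled cusps, and let $\mu^{\WP}_{g,n}$ be the volume measure of the Weil--Petersson symplectic form. Almost every surface has no non-trivial automorphism fixing the cusps. The horocycles $h_1,\ldots,h_n$ of length $1$ bound disjoint neighbourhoods of the cusps.

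An \emph{arc} is a complete geodesic, not necessarily simple, with both ends in cusps. Its length $\ell(\gamma)$ is measured in the universal cover, between the lifts of the unit horocycles centred at its two ends. Thus $d_{ij}$ is the least length of an arc from $i$ to $j$.

\paragraph{Penner coordinates.}
We use the following facts from \cite{Pen87,Pen92}. A \emph{decoration} is a choice of one horocycle, of any length, at each cusp. Any family of disjoint simple arcs extends to an ideal triangulation. The signed lengths $\ell_e$ of its edges, measured between the chosen horocycles, identify the decorated Teichm\"uller space with $\R^{6g-6+3n}$. The inverse map glues decorated ideal triangles so that their horocyclic segments match. The pull-back of the Weil--Petersson form to this space is a universal constant times
\begin{equation}\label{eq:penner}
\sum_{\text{triangles}}\big(\mathrm d\ell_{e_1}\wedge\mathrm d\ell_{e_2}+\mathrm d\ell_{e_2}\wedge\mathrm d\ell_{e_3}+\mathrm d\ell_{e_3}\wedge\mathrm d\ell_{e_1}\big),
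\end{equation}
where $e_1,e_2,e_3$ are the sides of the triangle in cyclic order.

\subsection{The transport problem}

A potential $f$ is \emph{admissible} if it satisfies the constraints in \eqref{eq:dual}. We will often use complementary slackness: a plan and an admissible potential are both optimal if and only if $f_j-f_i=d_{ij}$ on the support of the plan.

The connected components of the set of generic vectors are called \emph{chambers}. We say that $a$ lies on the \emph{wall} $A$ if its entries are non-zero and $A$, $A^c$ are the only proper non-empty subsets of total mass zero. In this case the restrictions of $a$ to $A$ and to $A^c$ are generic.

\begin{lemma}\label{lem:lp}
\begin{enumerate}
\item[(i)] For generic $a$, some optimal plan is supported on a compatible tree, and the optimal potential is unique modulo constants. The function $W$ is linear on each chamber.
\item[(ii)] If $a$ lies on the wall $A$, the optimal potentials modulo constants form a segment $\{f+\tau\one_A:0\le\tau\le\Delta_a\}$. For all $v$ of sum zero that are small enough in terms of $a$,
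\begin{equation}\label{eq:bend}
W(a+v)+W(a-v)-2W(a)=|v_A|\,\Delta_a .
\end{equation}
\end{enumerate}
The potential in (i) and the length $\Delta_a$ in (ii) are continuous and positively homogeneous functions of the costs.
\end{lemma}

\begin{proof}
An extreme plan is supported on a forest whose components have total mass zero. For generic $a$ this forest is a compatible tree, and complementary slackness determines the potential. The set of compatible trees is constant on a chamber, so there $W$ is a minimum of linear functions. By \eqref{eq:dual} it is also convex, hence it is linear.

On the wall $A$, the forest is connected or has components $A$ and $A^c$. So the potential is determined up to constants and multiples of $\one_A$. The allowed multiples are bounded, because $A$ and $A^c$ each contain a source and a sink. By \eqref{eq:dual} the optimal potentials form the subdifferential of $W$, and \eqref{eq:bend} follows from linearity on the two adjacent chambers. Finally, both quantities are finite differences of $W$, with steps that do not depend on the costs.
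\end{proof}

\subsection{The Brownian sphere}

\paragraph{The snake.}
Let $\ex$ be the normalized Brownian excursion. Given $\ex$, the process $Z$ is continuous, centred and Gaussian, with $Z_0=0$ and
\begin{equation}\label{eq:snake}
\E\big[(Z_t-Z_s)^2\mid\ex\big]=\ex_s+\ex_t-2\min_{[s,t]}\ex .
\end{equation}
The space $(\mathbf S,D,\mu)$ is the usual quotient of $[0,1]$ built from $(\ex,Z)$ \cite{LG13,Mie13}. It is normalized so that $Z_t-\min Z$ is the distance to the point where $Z$ is minimal. Its diameter is at most twice the oscillation $\osc Z=\max Z-\min Z$, which has moments of all orders.

By invariance under re-rooting \cite{MM06}, $(Z_{s+t}-Z_s)_t$ has the law of $Z$ for every $s$. Moreover $\ex_u$ is distributed as $\sqrt{u(1-u)}$ times the norm of a standard Gaussian vector of $\R^3$. Hence
\begin{equation}\label{eq:increment}
\E|Z_{s+u}-Z_s|=\sqrt{2/\pi}\;\E\sqrt{\ex_u}=8\kappa\,(u(1-u))^{1/4},\qquad 0\le u\le1 .
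\end{equation}

\paragraph{Convergence of punctured spheres.}
Let $X_n$ have law $\Pf^{\WP}_{0,n}$. Its \emph{spine}, the cut locus of $h_1$, is almost surely a binary plane tree whose leaves are the cusps $2,\ldots,n$. Each edge $e$ of the spine is dual to an arc from cusp $1$ to itself, whose length we denote by $\ell_e$. Follow the contour of the spine at constant speed during the time interval $[0,1]$. Let $e(t)$ be the edge visited at time $t$, and $R(t)$ the number of leaves visited so far. Set $s_n=2\pi(3j_0)^{-1/2}n^{1/4}$, where $j_0$ is the first positive zero of the Bessel function $J_0$.

\begin{theorem}[Budd \& Curien \cite{BC25}]\label{thm:BC}
The following convergences hold in distribution as $n\to\infty$.
\begin{enumerate}
\item[(i)] $\big(\frac{\ell_{e(t)}-\ell_{e(0)}}{2s_n},\frac{R(t)}n\big)_{t\in[0,1]}\to(Z_t,t)_{t\in[0,1]}$ for the uniform topology.
\item[(ii)] $(d_{ij}/s_n)_{1\le i<j\le N}\to(D(x_i,x_j))_{1\le i<j\le N}$ for every fixed $N$.
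\end{enumerate}
\end{theorem}

Statement (i) is the scaling limit of the labelled tree in Part~II of \cite{BC25}. Statement (ii) is the finite-dimensional form of the convergence of distances between unit horocycles, through which \cite[Theorem~2]{BC25} is proved in Part~III.

\section{The integration formula for tight forests}\label{sec:integration}

Declare each of the first $N$ cusps of $X\in\mathcal M_{g,n}$ to be a source or a sink. Given an admissible potential $f$, an arc $\gamma$ from a source $i$ to a sink $j$ is called \emph{$f$-tight} if $\ell(\gamma)=f_j-f_i$.

\begin{lemma}\label{lem:forest}
The $f$-tight arcs are simple and pairwise disjoint. For almost every $X$, they form a forest for every admissible $f$.
\end{lemma}

\begin{proof}
Suppose that two distinct lifts of $f$-tight arcs cross, one going from $i$ to $j$ and the other from $i'$ to $j'$. Exchange their halves beyond the crossing point. Both new paths have a corner, so straightening them gives arcs from $i$ to $j'$ and from $i'$ to $j$ of total length strictly less than $f_j+f_{j'}-f_i-f_{i'}$. This contradicts admissibility.

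A cycle of distinct $f$-tight arcs $\gamma_1,\ldots,\gamma_{2r}$ satisfies $\sum_m(-1)^m\ell(\gamma_m)=0$. This alternating sum does not depend on the decoration. It is a non-zero linear form in the Penner coordinates of a triangulation containing the cycle, so it vanishes on a null set. There are only countably many cycles to consider.
\end{proof}

Let $t$ be a plane forest on $[N]$ without isolated vertices, whose edges join sources to sinks. We assume that $t$ is \emph{rooted}: its components are ordered, and each has a distinguished sink corner. Its \emph{type} is the list $(N_1,\ldots,N_c)$ of the sizes of its components. Let $\mathcal A_t(X)$ be the set of families $\Gamma$ of disjoint simple arcs of $X$ that form the forest $t$, with the prescribed cyclic orders.

For $\Gamma\in\mathcal A_t(X)$, a potential $f$ is \emph{adapted} to $\Gamma$ if $f_j-f_i=\ell(\gamma)$ for each arc $\gamma\in\Gamma$ from $i$ to $j$. Adapted potentials exist, and they are unique up to one constant per component. Each defines a \emph{height} $H:\Gamma\to\R$. On an arc from $i$ to $j$, this is the arclength parameter that equals $f_i$ where the arc leaves $h_i$ and $f_j$ where it reaches $h_j$.

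Cutting along $\Gamma$ gives a connected surface $Y$ of genus $g$ with $n-N$ cusps. The $r$th component of $\Gamma$ becomes a \emph{crown} of $2N_r-2$ complete geodesic sides. These are separated by \emph{spikes}, one for each corner of the tree, which alternate between sinks and sources. We always regard $Y$ as equipped with its root spikes, and with the function $H$ on $\partial Y$ modulo one constant per crown. We say that a choice of $H$ is \emph{tight} if
\[
|H(p)-H(q)|\le d_Y(p,q)\qquad\text{for all }p,q\in\partial Y .
\]

\begin{lemma}\label{lem:tight}
An adapted potential is admissible if and only if its height is tight.
\end{lemma}

\begin{proof}
Assume that $f$ is admissible. Consider a path of length $L$ in $Y$ from $p\in\partial Y$ to $q\in\partial Y$. Let $i$ be the source of the arc containing $p$, and $j$ the sink of the arc containing $q$. Go from $i$ to $p$ along the first arc, follow the path, and go from $q$ to $j$ along the second arc. Straightening gives an arc from $i$ to $j$ of length at most
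\[
(H(p)-f_i)+L+(f_j-H(q)).
\]
This length is at least $f_j-f_i$, so $H(q)-H(p)\le L$.

Conversely, assume that $H$ is tight, and let $\gamma\notin\Gamma$ be an arc from a source $i$ to a sink $j$. Truncate it at depth $R$ beyond $h_i$ and $h_j$, and join its two ends to $\Gamma$ along horocycles. We get a path of length at most $\ell(\gamma)+2R+2e^{-R}$ between points of heights $f_i-R$ and $f_j+R$. The forest cuts it into finitely many paths of $Y$ with endpoints on $\partial Y$. Summing the tightness inequalities gives $f_j-f_i\le\ell(\gamma)+2e^{-R}$, and we let $R\to\infty$.
\end{proof}

\begin{proposition}[Integration formula]\label{prop:integration}
For every non-negative measurable function $\Phi$ of the cut surface, the integral
\[
\int_{\mathcal M_{g,n}}\sum_{\Gamma\in\mathcal A_t(X)}\Phi(Y)\dd\mu^{\WP}_{g,n}(X)
\]
depends on $t$ only through its type. In particular it does not depend on which cusps are sources.
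\end{proposition}

\begin{proof}
The pairs $(X,\Gamma)$ with $\Gamma\in\mathcal A_t(X)$ form a cover $\mathcal M^t$ of $\mathcal M_{g,n}$. The quantity above is the integral of $\Phi(Y)$ over $\mathcal M^t$ for the lifted measure. Let $t'$ have the same type as $t$. We construct a symplectomorphism $\mathcal M^t\to\mathcal M^{t'}$ that preserves $Y$.

The roots identify the sides of $Y$ with the sides of the edges of $t'$, in contour order. Glue the two sides of each edge of $t'$ by identifying points of equal height. The contour runs along one of them from source to sink and along the other from sink to source, so the result $X'$ is oriented. It has genus $g$ and $n$ ends, and the seams form the forest $t'$.

To see that $X'$ is complete, extend $\Gamma$ to an ideal triangulation of $X$. Decorate each cusp of $[N]$ with the horocycle that meets its incident arcs at height $0$, and the other cusps with their unit horocycles. On each side of $Y$, both horocycles then pass through the point of height $0$. So the horocyclic segments of the triangles still match after regluing. Therefore $X'$ is a decorated complete surface made of the same decorated triangles, in which the seams have signed length $0$. In particular $H$ is a height for the seams, and cutting $X'$ along them gives back $Y$. Exchanging $t$ and $t'$ gives the inverse map.

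Normalize $f$ to vanish at the root vertex of each component. The decoration of $X$ is then a smooth local section of the decorated Teichm\"uller space. The form \eqref{eq:penner} depends only on the side lengths of the triangles, and not on how they are glued. Its pull-backs through $X$ and through $X'$ therefore coincide, so the map is symplectic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Let $f$ be the optimal potential. The geodesics of any optimal plan are $f$-tight, and they connect $[N]$ because $a$ is generic. By Lemma~\ref{lem:forest}, the $f$-tight arcs almost surely form an embedded spanning tree. Hence the plan is unique and this tree is compatible with $a$. By Lemma~\ref{lem:tight}, its cut surface is tight.

Conversely, suppose that $t$ is a compatible plane tree and that $\Gamma\in\mathcal A_t(X)$ has a tight cut surface. Its adapted potential is admissible, hence optimal by complementary slackness. So $\Gamma$ is the tree of $f$-tight arcs.

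Root $T$ at one of its $N-1$ sink corners, chosen uniformly. For each compatible rooted plane tree $t$ we have shown that
\[
\E\big[\one_{T=t}\,\Phi(Y)\big]=\frac1{N-1}\,\E\Big[\sum_{\Gamma\in\mathcal A_t(X)}\one_{Y\text{ tight}}\,\Phi(Y)\Big].
\]
By Proposition~\ref{prop:integration}, the right-hand side depends on neither $t$ nor $a$. Take $\Phi=1$ and sum over $t$. This shows that the number of compatible plane trees does not depend on $a$. With a single source they are the $(N-2)!$ plane stars. All the claims follow, for the rooted tree and for $Y$ equipped with its root and its height.
\end{proof}

The same argument with two trees controls the bending of $W$ across a wall.

\begin{proposition}\label{prop:wall}
If $a$ lies on the wall $A$, the law of $\Delta_a$ under $\Pf^{\WP}_{g,n}$ depends on $a$ only through $|A|$ and $N$.
\end{proposition}

\begin{proof}
Let $\mathcal F$ be the set of plane forests made of a compatible tree on $A$ and a compatible tree on $A^c$, each with one fixed rooting. By Theorem~\ref{thm:tree}, $|\mathcal F|=(|A|-2)!\,(N-|A|-2)!$. For a cut surface $Y$ with two crowns, let $\Delta(Y)$ be the length of the interval of relative shifts of their heights for which $H$ is tight. We claim that, almost surely, for every $\varphi\ge0$ with $\varphi(0)=0$,
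\[
\varphi(\Delta_a)=\sum_{t\in\mathcal F}\ \sum_{\Gamma\in\mathcal A_t(X)}\varphi(\Delta(Y)).
\]

If $\Delta_a>0$, take $f$ in the interior of the segment of optimal potentials. No $f$-tight arc joins $A$ to $A^c$, and the $f$-tight arcs do not depend on the choice of $f$. They carry an optimal plan, so by Lemma~\ref{lem:forest} they form a forest $\Gamma_0$ of $\mathcal F$. Its cut surface has $\Delta(Y)>0$ by Lemma~\ref{lem:tight}.

Conversely, let $\Gamma$ be any term of the sum with $\Delta(Y)>0$. By Lemma~\ref{lem:tight} and complementary slackness, the optimal potentials are exactly the admissible potentials adapted to $\Gamma$. Thus $\Delta(Y)=\Delta_a$ and $\Gamma=\Gamma_0$. This proves the claim, and we conclude with Proposition~\ref{prop:integration}.
\end{proof}

\section{Optimal transport on the Brownian sphere}\label{sec:brownian}

\subsection{The law of the potential}

We first read the potential off the cut surface. Deep in a spike $c$ of $Y$, the horocyclic segment at height $H$ has length $e^{z_c-H}$ if $c$ is a sink spike, and $e^{H-z_c}$ if $c$ is a source spike. This defines a number $z_c$. The horocycle $h_i$ lies at height $f_i$ and has length $1$. Summing over the spikes around a cusp gives
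\begin{equation}\label{eq:softmax}
f_j=\log\sum_{c\text{ around }j}e^{z_c}\quad\text{for a sink }j,\qquad
f_i=-\log\sum_{c\text{ around }i}e^{-z_c}\quad\text{for a source }i .
\end{equation}
The vector $(z_c)$ modulo constants is a function of $Y$. By Theorem~\ref{thm:tree}, its law can be computed in the case of a single source.

\begin{lemma}\label{lem:star}
Let $g=0$, let cusp $1$ be the only source, and set $f_1=0$. If $c$ is the spike at a sink, and $e$ is the edge of the spine ending at that sink, then $z_c=\ell_e/2$. If $c$ is the source spike between two consecutive sinks, then
\[
\big|z_c-\tfrac12\min_e\ell_e\big|\le\log(8n),
\]
where $e$ runs over the edges met by the contour of the spine between these two sinks.
\end{lemma}

\begin{proof}
Work in the upper half-plane, with cusp $1$ at $\infty$ and stabilizer generated by $z\mapsto z+1$. The complement of the spine lifts to the Ford domain, which is the exterior of a family of half-discs centred on $\R$. One period of its boundary is the contour of the spine, and consists of fewer than $4n$ circular arcs. A side of the edge $e$ is equidistant from $\{\operatorname{Im}z=1\}$ and a horocycle of diameter $e^{-\ell_e}$, so it lies on a circle of radius $r_e=e^{-\ell_e/2}$.

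The boundary touches $\R$ at one point $\xi_j$ per period for each leaf $j$, and the vertical line above $\xi_j$ is the shortest arc from $1$ to $j$. The two sides of the edge $e$ ending at $j$ lie on the circles centred at $\xi_j\pm r_e$. The parabolic generator fixing $\xi_j$ pairs them, so it translates $1/(z-\xi_j)$ by $\pm1/r_e$. The unit horocycle at $\xi_j$ therefore has diameter $r_e$, which gives $z_c=d_{1j}=\ell_e/2$.

Let $\xi<\xi'$ correspond to two consecutive sinks. The spike between them has $z_c=-\log(\xi'-\xi)$. The diameters of the discs that bound the domain between $\xi$ and $\xi'$ cover $[\xi,\xi']$. They are also contained in it, since no open disc contains $\xi$ or $\xi'$. Hence $2\max_e r_e\le\xi'-\xi\le8n\max_e r_e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:law}]
Consider first $X_n$ with a single source. The labels of the cusps are exchangeable, so we may take the sinks to be $N-1$ leaves of the spine chosen uniformly. By Theorem~\ref{thm:BC}(i), their visit times converge to ordered uniform points independent of $Z$. By Lemma~\ref{lem:star}, the vector $(z_c/s_n)$ modulo constants converges in distribution to the list \eqref{eq:values}, read cyclically from a uniform sink position.

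For any generic $a$, Theorem~\ref{thm:tree} shows that $(z_c)$ has this same law and is independent of the uniform rooted tree $T$. The law of $T$ is invariant under moving the root and under reflection, so the starting point and the direction of the list play no role. The two expressions in \eqref{eq:softmax} differ from the maximum and from the minimum by at most $\log N$. Thus $f/s_n$ modulo constants converges in distribution to the vector described in the theorem. By Lemma~\ref{lem:lp} and Theorem~\ref{thm:BC}(ii), it also converges to the optimal potential on the Brownian sphere.
\end{proof}

\subsection{The mean cost}

The function $\E[W]$ is linear on each chamber, so we compute how it bends across the walls.

\begin{proposition}\label{prop:bending}
On the Brownian sphere, if $a$ lies on the wall $A$, then
\[
\E[\Delta_a]=4\kappa\,\mathrm B\big(|A|-\tfrac34,\,N-|A|-\tfrac34\big).
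\]
\end{proposition}

\begin{proof}
\textbf{Reduction to two sources.}
By Proposition~\ref{prop:wall}, Lemma~\ref{lem:lp} and Theorem~\ref{thm:BC}(ii), the law of $\Delta_a$ depends only on $|A|$ and $N$. So we may assume that the only sources are $1\in A$ and $2\in A^c$. Set
\[
\theta_j=d_{1j}-d_{2j},\qquad F_\tau=\mu\{x:D(x_1,x)-D(x_2,x)\le\tau\}.
\]
The only plan with no transport between $A$ and $A^c$ consists of two stars. Normalize $f_1=0$ and $f_2=\tau$, and impose equality along these stars. The resulting potential is admissible if and only if $\theta_j\le\tau$ for the sinks of $A$ and $\theta_j\ge\tau$ for the sinks of $A^c$. The length of this set of $\tau$ is $\Delta_a$. Hence
\[
\E[\Delta_a]=m(|A|-1,N-|A|-1),\qquad\text{where }m(p,q)=\E\int_\R F_\tau^{\,p}(1-F_\tau)^q\dd\tau .
\]

\noindent\textbf{An auxiliary problem.}
Fix $p,q\ge0$ and let $M=p+q+1$. Take generic masses close to
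\[
\big(-p-\tfrac12,\ -q-\tfrac12,\ \underbrace{1,\ldots,1}_{M},\ 0\big),
\]
with the last one positive. There are $M$ heavy sinks and one light sink, which we denote by $*$. A tree is compatible exactly when one heavy sink is adjacent to both sources, $p$ heavy leaves are attached to source $1$, $q$ heavy leaves are attached to source $2$, and $*$ is a leaf. We compute in two ways the mean of
\[
\Psi=\sum_{j\text{ heavy}}f_j-Mf_* .
\]

We first use Theorem~\ref{thm:law}. The potential of a leaf sink is a value $Z_{u_r}$, which has mean zero. The sink of degree two has potential $\max(Z_s,Z_t)$, whose mean is $\frac12\E|Z_s-Z_t|$. The light sink is attached to source $1$ with probability $(p+1)/(M+1)$. In that case the interval between $s$ and $t$ on the side of source $1$ has length $\mathrm{Beta}(p+2,q+1)$. Otherwise it has length $\mathrm{Beta}(p+1,q+2)$. The mixture has density $\frac{M!}{p!q!}u^p(1-u)^q$, so \eqref{eq:increment} gives
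\begin{equation}\label{eq:first}
\E[\Psi]=\frac{M!}{p!\,q!}\;4\kappa\,\mathrm B\big(p+\tfrac54,q+\tfrac54\big).
\end{equation}

We now solve the problem directly. Normalize $f_1=0$. Then $f_2$ is the $(p+1)$th smallest value of $\theta_j$ among heavy sinks, and $f_j=d_{1j}-(\theta_j-f_2)^+$ for every sink. All the $d_{1j}$ have the same mean. Let $K_\tau$ be the number of heavy sinks with $\theta_j\le\tau$, so that $f_2\le\tau$ if and only if $K_\tau>p$. Writing $(\theta_j-f_2)^+=\int\one_{f_2\le\tau<\theta_j}\dd\tau$, we get
\[
\E[\Psi]=\E\int_\R(K_\tau-MF_\tau)\one_{K_\tau>p}\dd\tau .
\]
Given the space and the two sources, $K_\tau$ is binomial with parameters $M$ and $F_\tau$. For such a variable, de Moivre's telescoping identity reads
\[
\sum_{r>p}(r-MF)\binom MrF^r(1-F)^{M-r}=\frac{M!}{p!\,q!}F^{p+1}(1-F)^{q+1}.
\]
Thus $\E[\Psi]=\frac{M!}{p!q!}\,m(p+1,q+1)$. Comparing with \eqref{eq:first} for $p=|A|-2$ and $q=N-|A|-2$ proves the proposition.
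\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
The two expressions in the theorem agree, as one sees by summing over the value $A$ of the set $\{i:U_i\le u\}$. Denote their common value by $w(a)$. Both $w$ and $\E[W]$ are continuous, symmetric, linear on chambers, and unchanged when a zero mass is removed.

Across the wall $A$, the second difference of $w$ comes from the two terms $A$ and $A^c$. It equals $4\kappa\,\mathrm B(|A|-\frac34,N-|A|-\frac34)|v_A|$. By \eqref{eq:bend} and Proposition~\ref{prop:bending}, the function $\E[W]-w$ does not bend across any wall. It is therefore linear on each cone where the signs of the $a_i$ are fixed. Such a cone is generated by vectors with one entry $-1$ and one entry $+1$, and on all of these $\E[W]-w$ takes the same value $\varepsilon$, whatever $N$ is. Hence
\[
\E[W(a)]-w(a)=\frac\varepsilon2\sum_i|a_i| .
\]
Now take $k$ masses $-1/k$ and $k$ masses $1/k$, and let $k\to\infty$. Both empirical measures converge to $\mu$, so $\E[W(a)]\to0$. The expectation in the integral defining $w(a)$ is at most $2u(1-u)$ and tends to $0$, so $w(a)\to0$. Thus $\varepsilon=0$.
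\end{proof}

\begin{remark}
Two known results follow, and neither was used. For $N=2$ we find
\begin{equation}\label{eq:c1}
\E[C_1]=2\kappa\,\mathrm B(\tfrac14,\tfrac14)=3\cdot2^{1/4}\,\Gamma(\tfrac54)/\sqrt\pi ,
\end{equation}
which is the value of $\E[\max Z]$ computed by Delmas \cite{Del03}, in our normalization. The values of $m(p,q)$ show that, on the sphere biased by $D(x_1,x_2)$, a Voronoi cell with uniform delay has mass $\mathrm{Beta}(\frac14,\frac14)$. This is a result of Mourichoux \cite{Mou25}.
\end{remark}

\section{The assignment problem}\label{sec:assignment}

\subsection{Exact law and mean}

Unit masses are not generic, so we use a classical device (compare \cite{SZ93}). Take $k+1$ sources $0,\ldots,k$ of mass $-k$, and $k$ sinks of mass $k+1$. This vector is generic because $k$ and $k+1$ are coprime.

The compatible trees are exactly those in which every sink has degree two. Indeed, a sink needs more mass than one source can provide, and there are only $2k$ edges. Conversely, if every sink has degree two, the source side of an edge contains $r+1$ sources and $r$ sinks for some $r<k$, so the edge carries mass $k-r>0$.

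Consider a compatible tree that carries an optimal plan, and delete a source $i_0$. What remains has exactly one perfect matching, which joins each sink to its neighbour farther from $i_0$. By complementary slackness, this matching is optimal for the remaining $k$ sources, and its cost is
\begin{equation}\label{eq:delete}
\sum_{j\text{ sink}}f_j-\sum_{i\text{ source},\ i\ne i_0}f_i .
\end{equation}

Independently of $Z$, place $k$ plus signs and $k$ minus signs at independent uniform points of the circle $\R/\mathbb Z$. Let $Q$ be the right-continuous function on the circle with $Q(0)=0$ that jumps by $\pm1$ at these points. A \emph{chord} is a connected component $I=[s,t)$ of one of the sets $\{Q>x\}$, other than the whole circle. There is one chord starting at each plus sign. Its \emph{cost} is
\[
c(I)=\max(Z_s,Z_t)-\inf\{Z_u:u\in I,\ Q(u)=Q(s)\}.
\]

\begin{proposition}\label{prop:chords}
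For every $k\ge1$, $C_k$ has the law of $\sum_Ic(I)$, where the sum is over all chords.
\end{proposition}

\begin{proof}
Apply Theorem~\ref{thm:law} to the masses above. Pairing the two corners of each sink gives a uniform non-crossing pairing of $u_1,\ldots,u_{2k}$. The sources are the $k+1$ regions into which this pairing cuts the disc, and source $0$ is a uniform region. Each pair bounds one interval $[s,t]$ of the circle that avoids this region. Put a plus sign at $s$ and a minus sign at $t$.

Matching the signs as parentheses recovers the pairing and the region. There are $(k+1)\mathrm{Cat}_k=\binom{2k}k$ pairings with a marked region, so the sign pattern is uniform. The intervals $[s,t)$ are then the chords, and the region just inside $[s,t)$ meets the circle along $\{u\in[s,t):Q(u)=Q(s)\}$. So \eqref{eq:delete} with $i_0=0$ equals $\sum_Ic(I)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:assignment}(i)]
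An integer-valued variable with real characteristic function $\phi$ has mean absolute value $\frac1{2\pi}\int_{-\pi}^\pi\frac{1-\phi(\theta)}{1-\cos\theta}\dd\theta$. For the difference of two independent $\mathrm{Bin}(k,u)$ variables, this equals
\[
2u(1-u)\sum_{j=0}^{k-1}\frac1{2\pi}\int_{-\pi}^\pi\big(1-4u(1-u)\sin^2\tfrac\theta2\big)^j\dd\theta .
\]
If $u$ is $\mathrm{Beta}(\frac14,\frac14)$, then $\rho_1=4u(1-u)$ is $\mathrm{Beta}(\frac14,\frac12)$. If $\theta$ is uniform, then $\rho_2=\sin^2\frac\theta2$ is $\mathrm{Beta}(\frac12,\frac12)$. Let $\rho=\rho_1\rho_2$, with independent factors. Theorem~\ref{thm:mean} gives
\[
\frac{\E[C_k]}{\E[C_1]}=\sum_{j=0}^{k-1}\E[(1-\rho)^j]=\sum_{i=0}^{k-1}(-1)^i\binom k{i+1}\frac{(\frac14)_i(\frac12)_i}{(\frac34)_i\,i!},
\]
where $(x)_i$ is the rising factorial. Together with \eqref{eq:c1} and the identity $(-1)^i\binom k{i+1}=k(1-k)_i/(2)_i$, this is the stated formula.

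For all $x>0$ we have $\Pf(\rho_1\le x)=4x^{1/4}/\mathrm B(\frac14,\frac12)+O(\min(x^{5/4},x^{1/4}))$. Since $\E[\rho_2^{-1/4}]=\mathrm B(\frac14,\frac12)/\pi$, we get $\Pf(\rho\le y)=\frac4\pi y^{1/4}+O(\sqrt y)$. Hence
\[
\E[(1-\rho)^j]=j\int_0^1(1-y)^{j-1}\Pf(\rho\le y)\dd y=\frac{\Gamma(\frac14)}\pi\,j^{-1/4}+O(j^{-1/2}).
\]
Summing over $j$ gives the expansion, because $\frac{4\Gamma(1/4)}{3\pi}\E[C_1]=\beta$.
\end{proof}

\subsection{Short and long chords}

Let $L_k(\delta)$ be the total cost of the chords of length greater than $\delta$, so that $C_k$ has the law of $L_k(0)$. The short chords account for most of the mean, and the long chords for the fluctuations. In this subsection $C$ denotes an absolute constant that may change from line to line.

\begin{proposition}\label{prop:short}
If $\delta$ is a power of $2$ with $1/k\le\delta\le1/4$, then
\[
\Var\big(L_k(0)-L_k(\delta)\big)\le Ck\,\delta^{1/4}.
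\]
\end{proposition}

\begin{proof}
Say that a chord has scale $\delta$ if its length lies in $(\delta/2,\delta]$ when $k\delta\ge2$, or in $(0,\delta]$ when $1\le k\delta<2$. Let $\Sigma$ be the total cost of the chords of scale $\delta$ that start in $[\frac14,\frac12)$. The increments of $Q$ and $Z$ are invariant in law under rotation. By the triangle inequality in $L^2$, applied to the four quarters of the circle and to the dyadic scales, it is enough to prove $\Var\Sigma\le Ck\delta^{1/4}$.

\smallskip\noindent\textbf{Removing the conditionings.}
The variable $\Sigma$ depends only on the increments of $Q$ and $Z$ on $[\frac14,\frac34]$. On this interval, $k$ uniform points have density $\Pf(\mathrm{Poisson}(k/2)=k-r)/\Pf(\mathrm{Poisson}(k)=k)\le C$ with respect to a Poisson process of intensity $k$, where $r$ is the number of points in the interval. With $\psi(x)=xe^{-2x^2}$, the increments of $\ex$ on this interval have density proportional to
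\[
\int_0^\infty\psi(x)\,\psi(x+B_{3/4}-B_{1/4})\,\one_{x+\min_{[1/4,3/4]}B>B_{1/4}}\dd x\le C
\]
with respect to those of a Brownian motion $B$. A bounded change of density increases the variance by at most a bounded factor. So we may assume that $Q$ is the difference of two independent Poisson processes of intensity $k$, and that $Z$ is defined by \eqref{eq:snake} with $B$ in place of $\ex$.

\smallskip\noindent\textbf{Blocks.}
For $0\le i<1/(4\delta)$, let $\Sigma_i\geq 0$ be the contribution to $\Sigma$ of the chords that start in $\frac14+[i\delta,(i+1)\delta)$. It depends only on the increments of $(Q,Z)$ on $J_i=\frac14+[i\delta,(i+2)\delta]$. Each of these chords costs at most $\osc_{J_i}Z$, which has $L^8$ norm $C\delta^{1/4}$ by scaling.

The chords longer than $\delta/2$ that start in a given interval of length $\delta/2$ are nested, so they start at distinct levels of $Q$. Hence, when $k\delta\ge2$, the number of chords in $\Sigma_i$ is at most $2\osc_{J_i}Q$. When $k\delta<2$ it is at most a $\mathrm{Poisson}(2)$ variable. In both cases its $L^8$ norm is at most $C\sqrt{k\delta}$, by Doob's inequality in the first case. Since $Q$ and $Z$ are independent,
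\[
\|\Sigma_i\|_8\le C\sqrt k\,\delta^{3/4}.
\]

\noindent\textbf{Covariances.}
Let $l\ge i+3$, and let $[x,y]$ be the gap between $J_i$ and $J_l$. Consider the event
\[
E_{il}=\Big\{\min_{[x,y]}B>\min_{J_i}B\ \text{ and }\ \min_{[x,y]}B>\min_{J_l}B\Big\}.
\]
For $s<t$ in $J_i$ and $s'<t'$ in $J_l$, the conditional covariance of $Z_t-Z_s$ and $Z_{t'}-Z_{s'}$ given $B$ is
\[
\min_{[s,s']}B+\min_{[t,t']}B-\min_{[s,t']}B-\min_{[t,s']}B .
\]
It vanishes outside $E_{il}$. So outside $E_{il}$, the variables $\Sigma_i$ and $\Sigma_l$ are conditionally independent given $(B,Q)$. Their conditional means are non-negative. They are also independent, being functions of the increments of $(B,Q)$ on disjoint intervals. By H\"older's inequality,
\[
\Cov(\Sigma_i,\Sigma_l)\le\E[\Sigma_i\Sigma_l\one_{E_{il}}]\le Ck\,\delta^{3/2}\,\Pf(E_{il})^{3/4}.
\]

Set $r=B_x-\min_{J_i}B$ and $r'=B_y-\min_{J_l}B$. On $E_{il}$, the path $B$ stays above $B_x-r$ on the first half of $[x,y]$, and above $B_y-r'$ on the second half. The variables $r$, $r'$ and the increments on the two halves are independent. The reflection principle gives
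\[
\Pf(E_{il})\le C\,\frac{\E[r]\,\E[r']}{y-x}\le\frac C{l-i}.
\]
Therefore $\Var\Sigma\le Ck\delta^{3/2}\sum_{i,l}(1+|i-l|)^{-3/4}\le Ck\delta^{3/2}\delta^{-5/4}=Ck\delta^{1/4}$.
\end{proof}

Let $\br$ be a standard Brownian bridge, independent of $(\ex,Z)$ and viewed as a function on the circle. For $\delta>0$, define
\[
\Xi_\delta=\sqrt2\int_\R\ \sum_{(s,t)}|Z_t-Z_s|\dd x ,
\]
where the sum runs over the components $(s,t)$ of $\{\br>x\}$ of length greater than $\delta$, other than the whole circle.

\begin{proposition}\label{prop:long}
As $k\to\infty$, $L_k(\delta)/\sqrt k$ converges in distribution to $\Xi_\delta$. The convergence holds jointly for finitely many $\delta>0$, and all moments converge.
\end{proposition}

\begin{proof}
By Donsker's theorem for empirical processes and Skorokhod's representation, we may assume that $Q/\sqrt{2k}\to\br$ uniformly, with $Z$ fixed. Each chord is a component of $\{Q>x\}$ for $x$ in an interval of length one. Thus
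\[
\frac{L_k(\delta)}{\sqrt k}=\sqrt2\int_\R\sum_Ic(I)\dd x ,
\]
where $I$ runs over the proper components of $\{Q>\sqrt{2k}\,x\}$ of length greater than $\delta$.

For all but countably many $x$, the level $x$ is not a local extremum of $\br$, and no component of $\{\br>x\}$ has length exactly $\delta$. For such $x$, the intervals $I$ converge to the components $(s,t)$ in the definition of $\Xi_\delta$. The subset of $I$ on which the infimum in $c(I)$ is taken reaches both ends of $I$, and $Q\le\sqrt{2k}\,x+1$ on it. It therefore converges to $\{s,t\}$, and
\[
c(I)\to\max(Z_s,Z_t)-\min(Z_s,Z_t)=|Z_t-Z_s|.
\]
The integrand is at most $\osc Z/\delta$, and it vanishes outside the range of $Q/\sqrt{2k}$. Dominated convergence gives the almost sure limit. Finally $L_k(\delta)\le\delta^{-1}\osc Q\,\osc Z$, and the moments of $\osc Q/\sqrt k$ are bounded by the Dvoretzky--Kiefer--Wolfowitz inequality.
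\end{proof}

\subsection{Proof of Theorem~\ref{thm:assignment}(ii) and (iii)}

\paragraph{Almost sure convergence.}
Propositions~\ref{prop:short} and~\ref{prop:long} with $\delta=1/4$ give $\Var C_k=O(k)$. By Chebyshev's inequality and the Borel--Cantelli lemma, $C_k/k^{3/4}\to\beta$ almost surely along $k=j^3$. Consecutive cubes differ by $O(k^{2/3})$, and $|C_{k+1}-C_k|\le\operatorname{diam}\mathbf S$ by the triangle inequality. This proves (ii).

\paragraph{Fluctuations.}
The same two propositions give $\Var(\Xi_{\delta'}-\Xi_\delta)=O(\delta^{1/4})$ for dyadic $\delta'<\delta\le1/4$. So the limit
\begin{equation}\label{eq:Xi}
\Xi=\lim_{j\to\infty}\big(\Xi_{2^{-j}}-\E[\Xi_{2^{-j}}]\big)
\end{equation}
exists in $L^2$. By Proposition~\ref{prop:short}, the centred versions of $L_k(0)/\sqrt k$ and $L_k(\delta)/\sqrt k$ differ by $O(\delta^{1/8})$ in $L^2$, uniformly in $k\ge1/\delta$. Letting $k\to\infty$ and then $\delta\to0$ shows that $(C_k-\E[C_k])/\sqrt k$ converges in distribution to $\Xi$.

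\paragraph{The limit is not Gaussian.}
Let $G=Z_{1/2}/\sqrt{\ex_{1/2}}$, and let $\eta_t$ be the minimum of $\ex$ between $t$ and $\frac12$, divided by $\sqrt{\ex_{1/2}}$. Write $Z=Z'+G\eta$. Then $G$ is a standard Gaussian variable independent of $(\br,\ex,Z')$, and $Z'$ is symmetric given $\ex$. For $K,\lambda>0$, consider the independent events
\[
\mathcal E=\Big\{\br_{1/2}<0,\ \min_{[1/8,3/8]}\br>K\Big\},\qquad\mathcal G=\{|G|>\lambda\}.
\]

Given $\br$, the difference $\Xi_\delta-\Xi_{1/4}$ for $\delta<1/4$ is a seminorm of $Z$. Its conditional mean given $(\br,G)$ is thus an even convex function of $G$, and so is non-decreasing in $|G|$. Conditioning on $\mathcal G$ can therefore only increase its mean. Letting $\delta\to0$, we get
\[
\E[\Xi\mid\mathcal E\cap\mathcal G]-\E[\Xi\mid\mathcal E]\ \ge\ \E[\Xi_{1/4}\mid\mathcal E\cap\mathcal G]-\E[\Xi_{1/4}\mid\mathcal E].
\]
On $\mathcal E$, each level $x\in(0,K)$ has a component $(s,t)$ with $0\le s<\frac18$ and $\frac38<t\le\frac12$. Since $\eta$ is non-decreasing on $[0,\frac12]$, Jensen's inequality gives
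\[
\E[\Xi_{1/4}\mid\mathcal E\cap\mathcal G]\ge c_0K\lambda,\qquad c_0=\sqrt2\,\E[\eta_{3/8}-\eta_{1/8}]>0 .
\]
So $\liminf_{\lambda\to\infty}\lambda^{-1}\E[\Xi\mid\mathcal E\cap\mathcal G]\ge c_0K$.

If $\Xi$ were Gaussian with variance $\sigma^2\ge0$, we would have
\[
\E[\Xi\mid\mathcal E\cap\mathcal G]\le\sigma\sqrt{-2\log\Pf(\mathcal E\cap\mathcal G)}=(\sigma+o(1))\lambda\qquad\text{as }\lambda\to\infty .
\]
This is a contradiction for $K>\sigma/c_0$.\qed

\subsection{Proofs of corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:rematch}]
Use the $k+1$ red cusps as sources of mass $-k$, and the blue cusps as sinks of mass $k+1$. By Theorem~\ref{thm:tree}, erasing the sinks of $T$ gives a uniform plane tree with $k$ edges and labelled vertices. After one source is deleted, every optimal matching uses only $f$-tight arcs. It is therefore the matching described before \eqref{eq:delete}. The matchings obtained by deleting two different sources differ exactly at the sinks on the path between them. Thus $\mathcal R_k$ is the distance between two given vertices of the uniform plane tree.

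A plane tree with $k$ edges and an ordered pair of vertices at distance $l$ is the same as a sequence of $2l$ rooted plane trees with $k-l$ edges in total. There are $\frac lk\binom{2k}{k-l}$ such sequences, and these numbers sum to $\frac12\binom{2k}k$. The limit follows from Stirling's formula.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:empirical}]
Apply Theorem~\ref{thm:mean} with $k$ masses $-1/k$ and $M$ masses $1/M$, and let $M\to\infty$. Dominated convergence on both sides gives the exact formula. For the asymptotics, use the symmetry $u\mapsto1-u$ and set $u=x/k$ on $[0,\frac12]$. The bound $\E|\mathrm{Bin}(k,x/k)-x|\le\min(2x,\sqrt x)$ justifies passing to the Poisson limit under the integral.
\end{proof}

\end{document}
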